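# Edge colouring in time $2^{O(n^{2-\varepsilon})}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the chromatic index of every simple $n$-vertex graph in deterministic time $2^{O(n^{2-\varepsilon})}$, for an absolute constant $\varepsilon>0$. This settles the open problem of whether time $2^{o(n^2)}$ is possible. We also show that the chromatic index is fixed-parameter tractable in $n/\Delta$. In particular, it is computable in polynomial time when the maximum degree $\Delta$ is any constant fraction of $n$.

## 1. Introduction

All graphs are simple. By Vizing's theorem the chromatic index $\chi'(G)$ is $\Delta$ or $\Delta+1$, and deciding which is NP-complete [1].

**Previous results.** For a graph with $m$ edges, the algorithm of Björklund, Husfeldt and Koivisto [2] computes $\chi'$ in time $2^m n^{O(1)}$. Akmal and Koana [3] improved this to randomised time $2^{m-3n/5}n^{O(1)}$. Both bounds are $2^{\Theta(n^2)}$ on dense graphs. Kowalik and Socała [4] call the existence of a $2^{o(n^2)}$ algorithm a notorious open problem, and Kulikov and Mihajlin [5] also record it as open.

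The recent algorithms refuting the Exponential Time Hypothesis count solutions of bounded-width CNF formulas on $N$ variables in time $2^{O(N\log\log N/\sqrt{\log N})}$ ([6]; see [7]). Even with an encoding of edge colouring by $O(m)$ variables, they would give only $2^{n^{2-o(1)}}$. We do not use them.

For dense graphs, the Overfull Conjecture of Chetwynd and Hilton [8] predicts a polynomial algorithm when $\Delta>n/3$. The strongest results in this direction that we know are due to Chen, Folz and Shan [9]. Their polynomial algorithms need the degree to exceed a specific fraction of $n$. For example, they cover general graphs with $\Delta$ at least about $n/4$, and large regular graphs of even order with $\Delta\ge n/(6-c)$ for fixed $c>0$.

**New results.**

**Theorem 1.** There is an absolute constant $\varepsilon>0$ such that $\chi'(G)$ can be computed deterministically in time $2^{O(n^{2-\varepsilon})}$.

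**Theorem 2.** There is an absolute constant $C$ such that, for $\Delta\ge1$, $\chi'(G)$ can be computed deterministically in time $2^{O((n/\Delta)^C)}n^{O(1)}$. This is polynomial whenever $\Delta\ge n/(\log n)^{1/C}$.

We do not optimise the constants, and our $\varepsilon$ is very small.

**Method.** Our counting step (Lemma 5) resembles Cygan and Kowalik's channel assignment algorithm [10], which builds on [2]. One counts tuples of *relaxed* colour classes, enforces covering by inclusion–exclusion, and evaluates the terms by the fast zeta transform. We relax colour classes so far that the sum and the transform collapse to a small lattice. The main work is to prove that this loses nothing.

Let $G=(V,E)$ be $k$-regular and let $\mathcal Q$ be a partition of $V$. A **$\mathcal Q$-factor** is a set $S\subseteq E$ with
$$\sum_{v\in Q}d_S(v)=|Q|\qquad\text{for every }Q\in\mathcal Q,$$
where $d_S(v)$ is the number of edges of $S$ at $v$. A **$\mathcal Q$-colouring** is a partition $(E_1,\dots,E_k)$ of $E$ into $\mathcal Q$-factors. Every proper $k$-edge-colouring is a $\mathcal Q$-colouring. This is the outline notion of Hilton's amalgamation method for complete graphs [11]. We prove a converse for arbitrary dense regular graphs.

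**Theorem 3.** There are absolute constants $t_0,C_0$ with the following property. Let $G$ be $k$-regular on $n$ vertices, and let $t$ be an integer with
$$t\ge \max\{t_0,\ n/k,\ \log\log n\},\qquad n\ge t^{C_0}.$$
In time $n^{O(1)}$ one can compute a partition $\mathcal Q$ with at most $t^{C_0}$ parts such that $G$ is $k$-edge-colourable if and only if it has a $\mathcal Q$-colouring.

The proof turns a $\mathcal Q$-colouring into a decomposition of $G$ into perfect matchings and regular bipartite graphs. Finishing an edge colouring across a random bipartition is an idea of Perković and Reed [12].

**Tools.** Logarithms are natural. We use these standard results.

- **Kőnig.** A bipartite graph of maximum degree $\Delta$ is $\Delta$-edge-colourable.
- **Borodin–Kostochka–Woodall [13].** A bipartite graph can be properly edge-coloured from any lists with $|L(uv)|\ge\max\{d(u),d(v)\}$.
- **Birkhoff.** A fractional perfect matching of a bipartite graph is a convex combination of perfect matchings.
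- **Steinitz lemma [14].** Vectors in $\mathbb R^q$ of norm at most $K$ with sum zero can be ordered so that all partial sums have norm at most $qK$.
- **Chernoff.** For $0<\xi\le1$, a sum of independent indicators with mean at most $\lambda$ deviates from its mean by more than $\xi\lambda$ with probability at most $2e^{-\xi^2\lambda/3}$.
- **McDiarmid.** Suppose that changing the $i$th of several independent variables changes $X$ by at most $c_i$. Then $\Pr(|X-\mathbb EX|\ge\lambda)\le2\exp(-2\lambda^2/\sum c_i^2)$.

We also use the following standard consequence of flow integrality.

**Splitting fact.** Let $\ell\geq 1$. An integer matrix $D$ with zero row and column sums is a sum of $\ell$ such matrices, each lying entrywise between $\lfloor D/\ell\rfloor$ and $\lceil D/\ell\rceil$.

To see this, round $D/\ell$ to an integer matrix with zero row and column sums, subtract it from $D$, and use induction on $\ell$.

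## 2. The algorithm

**Lemma 4.** From an $n$-vertex graph $G$ of maximum degree $k\ge2$, one can construct in polynomial time a $k$-regular graph on $O(n)$ vertices that is $k$-edge-colourable if and only if $G$ is.

*Proof.* We only add vertices and edges, so it suffices to show that colourings extend. The *deficiency* of $v$ is $k-d(v)$.

Suppose we join new vertices to old ones, keeping all degrees at most $k$. Suppose also that, for each new edge $vu$ with $v$ old, $u$ has no more new edges than $v$. Then every colouring extends: give $vu$ the list of colours missing at $v$ and apply [13]. The first two steps below have this form.

*Step 1.* For each $j\geq0$, split the vertices with deficiency in $[2^j,2^{j+1})$ into as few groups as possible of size at most $\lceil 2^{j-1}\rceil$. Give each group $2^{j+1}$ new vertices, and join each member to as many of them as its deficiency. This adds at most $4n+4k$ vertices. Now every deficiency is $0$ or at least $h:=\lfloor k/2\rfloor$.

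*Step 2.* Add $\ell$ isolated vertices, where $k\le\ell\le2k$, and mark $\ell'<k$ of them. The *demand* of a vertex is its deficiency, less one if it is marked. Since $\ell k-\ell'$ ranges over $k(k+1)$ consecutive integers, we can make the total demand $S$ divisible by $h^2$. We have $k\le S/h=O(n)$. Add $S/h$ new vertices and meet the demands by edges to them, in cyclic order. The graph stays simple, and each of these new vertices has degree $h$.

*Step 3.* Take two identically coloured copies of the graph. Join each marked vertex to its copy, using their common missing colour. Split the last $S/h$ vertices into blocks $U$ of size $h$, with copies $\bar U$. For each block add sets $X,\bar X$ of size $k-h$, and add all edges $U$–$X$, $X$–$\bar X$ and $\bar X$–$\bar U$. The result is $k$-regular on $O(n)$ vertices.

We colour these last edges by Ryser's argument [15]. The bipartite graph joining each $u\in U$ to its missing colours has maximum degree $k-h$. It splits into $k-h$ matchings covering $U$. Use one matching for each $x\in X$ to colour the edges from $x$ to $U$.

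Now each vertex of $X\cup\bar U$ misses $k-h$ colours. A colour that was missing at $\nu$ vertices of $U$ is missing at $(k-h-\nu)+\nu=k-h$ vertices of $X\cup\bar U$. So the corresponding bipartite graph splits into $k-h$ perfect matchings. Use one to colour the edges at each vertex of $\bar X$. ∎

The **classes** of a partition $\mathcal Q$ are the nonempty sets of edges between two given parts or inside one given part. The **type** of $S\subseteq E$ is the vector $(|S\cap\tau|)_\tau$, indexed by the classes $\tau$.

**Lemma 5 (the sieve).** The $\mathcal Q$-colourings of a $k$-regular graph can be counted in time $n^{O(1)}\prod_\tau(|\tau|+1)$.

*Proof.* Every $\mathcal Q$-factor has $n/2$ edges, so a $k$-tuple of factors that covers $E$ also partitions $E$. Let $f$ be the indicator function of $\mathcal Q$-factors, and let $(\zeta f)(X)=\sum_{S\subseteq X}f(S)$. By inclusion–exclusion, the number of $\mathcal Q$-colourings is
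$$\sum_{X\subseteq E}(-1)^{|E\setminus X|}(\zeta f)(X)^k.$$
The value $f(S)$ depends only on the type of $S$. Grouping the sets $X$ by their type $j$ gives
$$\sum_j \hat f(j)^k\prod_\tau(-1)^{|\tau|-j_\tau}\binom{|\tau|}{j_\tau},
\qquad\text{where}\quad \hat f(j)=\sum_{x\le j}f(x)\prod_\tau\binom{j_\tau}{x_\tau}.$$
The map $f\mapsto\hat f$ is a Kronecker product of one-dimensional transforms. As in the fast zeta transform, apply these one coordinate at a time. All integers have polynomially many bits. ∎

**Proof of Theorem 1, assuming Theorem 3.** The case $\Delta\le1$ is trivial. By Vizing's theorem and Lemma 4, it suffices to decide $k$-edge-colourability of a $k$-regular graph with $n$ large. Put $t=\lfloor n^{1/(2C_0)}\rfloor$.

If $k\ge n/t$, Theorem 3 gives a partition with at most $t^{2C_0}\le n$ classes. Lemma 5 then takes time $2^{O(n\log n)}$.

If $k<n/t$, apply Lemma 5 to the partition into singletons, whose factors are the perfect matchings. This takes time $2^{nk/2}n^{O(1)}=2^{O(n^2/t)}$.

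Thus $\varepsilon=1/(2C_0)$ works. ∎

## 3. Constructing the partition

From now on $G,k,n,t$ are as in Theorem 3. Put
$$p=t^2,\quad \gamma=t^{-14},\quad \delta=t^{-30},\quad \alpha=t^{-40},\quad T=t^{64},\quad \beta=t^{-140}.$$
Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute and do not depend on $t_0$ or $C_0$, which are chosen last. We may therefore assume that **$t$ exceeds every absolute constant that occurs, and that every quantity of size $(t\log n)^{O(1)}$ that occurs is at most $n^{0.01}$.**

### 3.1 Parts joined by many short paths

The next lemma is in the style of dependent random choice.

**Lemma 6.** In polynomial time one can partition $V$ into $V_1,\dots,V_p$, each of size at least $k/(3p)$, so that any two vertices of the same part are joined by at least $2\gamma n^3$ paths of length four.

*Proof.* Call an ordered pair of vertices *weak* if it has fewer than $n/(16t^7)$ common neighbours. Call a vertex *good* if its neighbourhood contains at most $n^2/(8t^6)$ weak pairs. By double counting, at most $n/(2t)\le k/2$ vertices are not good. So every vertex has at least $n/(2t)$ good neighbours.

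Hence, for any vertex set, some good vertex is adjacent to at least a $1/(2t)$ fraction of it. Greedily choose good vertices with neighbourhoods $W_1,\dots,W_p$ that together miss at most $ne^{-t/2}\le k/2$ vertices. Repetitions are allowed.

Let $U_i$ be the set of vertices with at least $k/(2p)$ neighbours in $W_i$. The sets $U_i$ cover $V$. Counting edge ends in $W_i$ gives $k^2\le k|U_i|+nk/(2p)$, so $|U_i|\ge k/2$. Choose disjoint subsets of the $U_i$ of size $\lfloor k/(2p)\rfloor$, and extend them to a partition with $V_i\subseteq U_i$.

Let $u,v\in V_i$ be distinct. There are at least $n^2/(4t^6)$ pairs $(a,b)\in W_i^2$ with $ua,bv\in E$, and at least $n^2/(8t^6)$ of them are not weak. This gives at least $n^3/(128t^{13})$ walks of length four from $u$ to $v$. Only $O(n^2)$ of these are not paths. ∎

### 3.2 Thick and thin classes

For $S\subseteq V$, let $\mathcal P(S)$ be the partition consisting of the sets $V_i\setminus S$ and the singletons of $S$.

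Start with $Z=\emptyset$. Suppose that some unmarked pair $i\le j$ has fewer than $Tk$ edges between $V_i\setminus Z$ and $V_j\setminus Z$. Mark the pair, and add to $Z$ every vertex incident with more than $\beta k$ of these edges. Repeat while possible. At the end $|Z|\le2p^2T/\beta$.

Write $\mathcal P=\mathcal P(Z)$ and $P_i=V_i\setminus Z$. Unless stated otherwise, classes and types now refer to $\mathcal P$. There are four kinds of class.

- A class between $P_i$ and $P_j$, possibly with $i=j$, is **thick** if it has at least $Tk$ edges.
- Such a class is **thin** otherwise. It then has maximum degree at most $\beta k$.
- A class between a vertex of $Z$ and some $P_i$ is a **star**.
- Each edge inside $Z$ is a class by itself.

An edge is *thick* if its class is. Let $F$ be the set of all other edges. Then
$$d_F(v)\le p\beta k+|Z|\le 2p\beta k\qquad(v\notin Z).\tag{1}$$

A **link** is a path of four thick edges. Between two given vertices outside $Z$, at most $(3|Z|+8p\beta k)n^2\le\gamma n^3$ paths of length four are not links. Therefore
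$$\text{any two vertices of the same }P_i\text{ are joined by at least }\gamma n^3\text{ links.}\tag{2}$$

Define
$$w(v)=\sum_{\tau\text{ thick}}\frac{d_\tau(v)}{|\tau|},\qquad s=|Z|+2p^2T,\qquad Z'=Z\cup\{v:w(v)>\delta/s\},$$
and extend $w$ additively to vertex sets. Then $w(v)\le1/T$ and $w(V)\le2p^2$, so $|Z'|=t^{O(1)}$.

### 3.3 A small set that controls all conflicts

**Lemma 7.** Let $q,s\ge1$, and let the edges of a graph be partitioned into at most $q$ *sorts*. In polynomial time one can find a set $Y_0$ of $(2qs)^{O(1)}$ vertices with the following property.

Consider any edge colouring that uses each colour at most $s$ times and has no two edges of equal colour meeting in $Y_0$. It can be made proper by repeatedly exchanging the colours of two edges of the same sort.

*Proof.* Put $L=40qs$, $D=qL$ and $B=10qsD$. For each sort, put into $Y_1$ the $L$ vertices of highest degree in that sort, or all vertices if there are fewer than $L$. Thus $|Y_1|\le D$. For a sort $\tau$, let $\hat d_\tau$ be the maximum of $D$ and all $d_\tau(v)$ with $v\notin Y_1$.

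The *tail* of $\tau$ consists of its edges with no end in $Y_1$. A *fan* consists of the edges of one sort from one fixed $y\in Y_1$ to vertices outside $Y_1$. Assign levels to edges as follows.

- Level $0$ contains the edges inside $Y_1$, the fans with at most $B$ edges, and the tails with at most $B$ edges and $\hat d_\tau=D$.
- Level $1$ contains the other fans.
- The other tails receive levels $2,3,\dots$ in order of nondecreasing $\hat d_\tau$.

Let $Y_0$ consist of $Y_1$ and all ends of level-$0$ edges. It has the required size.

A vertex outside $Y_1$ meets at most $D+qD\le2qD$ edges of level at most $1$. If the tail of $\tau$ has level $i\ge2$, such a vertex meets at most $2q\hat d_\tau$ edges of level at most $i$.

A *conflict* is a pair of adjacent edges of equal colour, and its level is the larger of their levels. Initially no conflict has level $0$ or occurs at a vertex of $Y_1$. We preserve this. Take a conflict of level $i\ge1$, and let $e$ be an edge of it of level $i$. Let $U$ be the set of at most $2s$ vertices covered by the colour of $e$. We choose an edge $e'$ of the same sort.

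*Case $i=1$.* Write $e=yv$ with $y\in Y_1$. Its fan has more than $B\ge2s+2qD$ edges, all of different colours. Choose $e'=yv'$ in the fan so that $v'\notin U$ and the colour of $e'$ occurs on no edge of level at most $1$ at $v$.

*Case $i\ge2$.* Let $\tau$ be the sort of $e$. We claim that more than $4qs\hat d_\tau$ edges of $\tau$ avoid $U$. If $\hat d_\tau=D$, the tail supplies more than $B-2sD$ such edges. Otherwise $L$ vertices have degree at least $\hat d_\tau$ in $\tau$, so the number of edges avoiding $U$ is at least
$$\tfrac12(L-2s)(\hat d_\tau-2s)\ge L\hat d_\tau/8=5qs\hat d_\tau .$$
This proves the claim. At most $4q\hat d_\tau$ colours occur on edges of level at most $i$ at the ends of $e$, and these colours occupy at most $4qs\hat d_\tau$ edges. Choose $e'\in\tau$ that avoids $U$ and has none of these colours.

In either case, exchange the colours of $e$ and $e'$. Now $e'$ is in no conflict. Every conflict of $e$ has level greater than $i$ and occurs outside $Y_1$. So the vector of conflict counts, listed by increasing level, decreases lexicographically. The process therefore ends with a proper colouring. ∎

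Apply Lemma 7 to $F$, with the above $s$, taking as sorts the classes of $\mathcal P(Z')$ contained in $F$. Put
$$Y=Y_0\cup Z',\qquad \mathcal Q=\mathcal P(Y).$$
This partition has $t^{O(1)}$ parts and is computed in polynomial time. To prove Theorem 3, it remains to turn a $\mathcal Q$-colouring into a proper colouring. Only existence matters in that argument.

## 4. A normal form for relaxed colourings

**Lemma 8.** Let $\phi:E\to\mathbb R^d$ satisfy $\|\phi(e)\|_2\le2$, and extend $\phi$ additively to edge sets. If $G$ has a $\mathcal Q$-colouring, then it has one with
$$\|\phi(E_c)-\phi(E)/k\|_2\le40p^2+8pd\qquad\text{for every colour }c.$$

*Proof.* For two colours $c,c'$, call $S\subseteq E_c\cup E_{c'}$ *balanced* if, in each part of $\mathcal Q$, it has equally many edge ends of the two colours. Swapping the two colours on a balanced set gives another $\mathcal Q$-colouring. The set $E_c\cup E_{c'}$ is balanced, so it splits into minimal nonempty balanced sets.

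Let $S$ be such a minimal set. Contract the parts, keeping loops, and pair ends of opposite colours at each node. By minimality, $S$ becomes one closed alternating trail. It cannot leave a node twice along edges of the same colour, because the portion between the two departures would be balanced. So it visits each node at most twice. Hence $S$ has equally many edges of both colours, and at most $2p$ edges of each colour that are not inside $Y$.

Choose a $\mathcal Q$-colouring with as many colours as possible on edges inside $Y$. Since $|Y|^2<k$, some colour $c'$ does not occur there. Suppose a colour $c$ occurs there more than $2p$ times. Take a minimal balanced set for $c,c'$ containing one of these edges. It has at most $2p$ edges of colour $c'$, and hence at most $2p$ of colour $c$. Swapping it makes both colours occur inside $Y$, a contradiction. So each colour has at most $2p$ edges inside $Y$.

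Keep the colours inside $Y$ fixed, and minimise $\sum_c\|\phi(E_c)\|_2^2$. Fix $c,c'$ and split $E_c\cup E_{c'}$ into minimal balanced sets. Those containing an edge inside $Y$ have at most $4p+16p^2\le20p^2$ edges in total. They contribute a vector of norm at most $40p^2$ to $\phi(E_c)-\phi(E_{c'})$. Each other set contributes a vector $z_j$ of norm at most $8p$, and swapping the set negates $z_j$.

Following Bárány and Grinberg [16], take a vertex of the polytope
$$\Big\{\lambda:\ \sum_j\lambda_jz_j=0,\ -1\le\lambda_j\le1\Big\}.$$
At most $d$ of its coordinates differ from $\pm1$. Rounding them gives signs with $\|\sum_j\pm z_j\|_2\le8pd$. So swaps can achieve $\|\phi(E_c)-\phi(E_{c'})\|_2\le40p^2+8pd$. By the parallelogram law, the minimiser already satisfies this bound. Averaging over $c'$ finishes the proof. ∎

**Lemma 9 (normal form).** If $G$ has a $\mathcal Q$-colouring, then it has a $\mathcal P$-colouring such that, with $F_c=E_c\cap F$:

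- **(N1)** Each $F_c$ is a matching, $|F_c|\le s$, and $w(V(F_c))\le4\delta$.
- **(N2)** We have $|E_c\cap\tau|=(1\pm\delta)|\tau|/k$ for thick $\tau$, and $|E_c\cap\tau|\le2T$ for thin $\tau$.
- **(N3)** The number $\theta$ of distinct types among the $E_c$ is at most $t^{O(1)}\log n$.

*Proof.* Give $\phi$ one indicator coordinate for each thick or thin class. Add a last coordinate equal to $\frac T2w(e\cap Z')$ for $e\in F$, and to $0$ otherwise. The error in Lemma 8 is then at most $t^7$. This gives (N2), and hence $|F_c|\le|Z|+2p^2T=s$.

By (1) we have $\sum_vw(v)d_F(v)\le4p^3\beta k\le\delta k$. So the last coordinate gives
$$\sum_{e\in F_c}w(e\cap Z')\le\delta+2t^7/T\le2\delta.\tag{3}$$
All these properties depend only on the $\mathcal P(Z')$-type of $E_c$, which is determined by its $\mathcal Q$-type.

Next we use the support reduction of Eisenbrand and Shmonin [17]. Any $k$ types of $\mathcal Q$-factors that sum to the $\mathcal Q$-type of $E$ are realised by a $\mathcal Q$-colouring. Suppose more than $|\mathcal Q|^2\log_2(n^2+1)$ distinct $\mathcal Q$-types occur. By pigeonhole, two different sets of these types have equal sums, and we may take the sets disjoint. They have equal size, since each type has coordinate sum $n/2$. Repeatedly replace one copy of each type in the first set by one copy of each type in the second, until some type disappears. No new type is introduced. Iterating gives (N3).

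Finally, each colour occurs once at each vertex of $Y$, so Lemma 7 makes the colouring proper on $F$. Its exchanges preserve all $\mathcal P(Z')$-types. The result is therefore a $\mathcal P$-colouring with all the properties above. By (3), $w(V(F_c))\le2\delta+2s\cdot\delta/s=4\delta$. ∎

## 5. From the normal form to a proper colouring

Fix a colouring as in Lemma 9. We group most colours into batches of equal type. Each batch will become a regular bipartite graph, and each remaining colour will become a perfect matching.

### 5.1 Batches

Put $\mu=\delta^2/\log^2n$ and $r=\lfloor\alpha\mu k/(s\theta)\rfloor$. Split the colours of each type into **batches** of exactly $r$ colours, with fewer than $r$ left over. Colours in no batch are **loose**.

Suppose that the number of edges of some class with batched colours is positive, but is at most $\alpha k$ for a thin class or at most $\alpha k/s$ for a star. Dissolve all batches using that class, making their colours loose. Repeat while possible.

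Each class triggers this at most once, and every colour of a dissolved batch uses the triggering class. So the number of loose colours is at most
$$\theta r+p^2\alpha k+p|Z|\alpha k/s\le\delta k/p^2.\tag{4}$$
A colour with an edge inside $Z$ has a unique type, so it is loose.

Number the surviving batches $1,\dots,N$. Then
$$(1-\delta)k\le rN\le k,\qquad \frac1{2\alpha\mu}\le N\le(t\log n)^{O(1)},\qquad \log N=O(t).$$
The last bound uses $t\ge\log\log n$.

### 5.2 Signings

For a subgraph $H$ of $G$, write $\tau^H=\tau\cap E(H)$. Call $H$ **intact** if all of the following hold.

- It misses at most $2s$ vertices and has no edge inside $Z$.
- Each of its vertices outside $Z$ meets at least $(1-2\delta)k$ thick edges of $H$.
- Every thick class has $|\tau^H|\ge(1-8\delta)|\tau|$.
- If $\tau^H\ne\emptyset$, then $|\tau^H|>\alpha k$ for thin $\tau$, and $|\tau^H|>\alpha k/s$ for a star $\tau$.

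We ignore classes with $\tau^H=\emptyset$. In an intact graph,
$$d_{\tau^H}(v)\le2|\tau^H|/T\qquad(v\notin Z).\tag{5}$$
By (2), any two vertices of $P_i\cap V(H)$ are joined in $H$ by at least $\gamma n^3-(6s+8\delta k)n^2\ge\gamma n^3/2$ links.

A **signing** of $H$ gives each vertex a sign, with plus on all of $Z$. Its **cells** are the sets $P_i^+$ and $P_i^-$ of plus and minus vertices in $P_i\cap V(H)$. An edge **crosses** the signing if its ends have opposite signs.

A class between different parts $P_i,P_j$ has two **directions**, $(P_i,P_j)$ and $(P_j,P_i)$. For such a class put $\rho_\tau=1/4$. A class inside $P_i$ has the single direction $(P_i,P_i)$, and a star has the single direction $(\{z\},P_i)$. For these put $\rho_\tau=1/2$.

An edge **fits** $(P,P')$ if it has a plus end in $P$ and a minus end in $P'$. Each crossing edge fits exactly one direction. Under a uniformly random signing, an edge of $\tau$ fits a given direction of $\tau$ with probability $\rho_\tau$.

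A **slot** of $\tau$ is a pair $(g,a)$ of a batch $g$ and a direction $a$ of $\tau$. Given signings $\sigma_1,\dots,\sigma_N$, an edge fits $(g,a)$ if it fits $a$ under $\sigma_g$.

**Lemma 10.** Let $H$ be intact. Let $b_{g,i}$ be integers within $2s$ of $|P_i|/2$. For each class, let $\pi$ be a probability distribution on its slots with all values at most $\mu$. Then there are signings $\sigma_1,\dots,\sigma_N$ such that $|P_i^+|=b_{g,i}$ under $\sigma_g$, and the following hold.

- **(S1)** For each $g$, every vertex of $H$ outside $Z$ meets $(\frac12\pm O(\delta))k$ thick edges of $H$ that cross $\sigma_g$.
- **(S2)** Each slot of $\tau$ is fitted by $(1\pm O(\delta))\rho_\tau|\tau^H|$ edges. For two slots of $\tau$ from different batches, at least $|\tau^H|/20$ edges fit both.
- **(S3)** For each edge of $\tau^H$, the slots that it fits have total $\pi$-mass $(1\pm O(\delta))\rho_\tau$.
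- **(S4)** Let $g\ne h$, and let $u,v\in P_i\cap V(H)$ be distinct. Each pattern of $\sigma_g$- and $\sigma_h$-signs on the three interior vertices occurs on at least $\gamma n^3/200$ links from $u$ to $v$ in $H$.
- **(S5)** For any three different batches, each of the eight sign patterns occurs on at least $|P_i|/10$ vertices of $P_i$.
- **(S6)** Any two vertices of $P_i\cap V(H)$ agree in at least two signings.

*Proof.* Choose all signs outside $Z$ independently and uniformly, and apply McDiarmid's inequality.

For (S2), consider the fraction of $\tau^H$ that fits one given slot, or two given slots from different batches. Its mean is $\rho_\tau$ or $\rho_\tau^2\ge1/16$, respectively. By (5), the squared influences of the vertices sum to at most $4/T$. So a deviation of $\delta$ has probability at most $2e^{-t^4/2}$. There are only $t^{O(1)}N^2=e^{O(t)}$ such fractions.

For (S3), the squared influences of the $N$ signings sum to at most $\mu$. So a deviation of $\delta$ has probability at most $2e^{-2\log^2n}$. For (S6), two given vertices agree in at least $N/3$ signings, except with probability $e^{-\Omega(N)}$.

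The following quantities are concentrated except with probability $\exp(-n^{\Omega(1)})$ each.

- The number of neighbours of either sign along thick edges at a vertex is within $\delta k$ of its mean.
- Each count in (S4) is at least $\gamma n^3/150$. Its mean is at least $\gamma n^3/128$, and each vertex has influence at most $3n^2$.
- The counts in (S5) and the cell sizes are within $n^{0.6}/2$ of their means.

Fix an outcome satisfying all these estimates.

To obtain the exact cell sizes, we must flip at most $n^{0.6}$ signs for each $(g,i)$, and hence at most $n^{0.61}$ in total. Call $v$ *light* if $\sum_\tau d_{\tau^H}(v)/|\tau^H|\le n^{-0.9}$. At most $n^{0.91}$ vertices are not light, and every cell has at least $n^{0.99}$ vertices. So all flips can be made at distinct light vertices.

The flips change the neighbour counts and the counts in (S5) by at most $n^{0.61}$. They change the fractions in (S2) by at most $n^{-0.29}$, the masses in (S3) by at most $2\mu$, the counts in (S4) by at most $3n^{2.61}$, and the agreement counts in (S6) by at most $2$. All the properties survive. ∎

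We need one more definition. Let $S$ be $E_c$ for a batched colour $c$, or $E_c\setminus F$ for a loose colour $c$. Define an integer matrix $y_S$, with rows and columns indexed by $\mathcal P$, by dividing each $|S\cap\tau|$ as evenly as possible among the directions of $\tau$. All other entries are zero.

The row sum and the column sum of $y_S$ at $P_i$ add up to the number of ends of $S$ in $P_i$. They differ by at most $p+|Z|\le s$. By (N2),
$$y_S(a)=(1\pm O(\delta))\,2\rho_\tau|\tau|/k\quad\text{for each direction }a\text{ of a thick class }\tau.\tag{6}$$

### 5.3 The loose colours

For each loose colour $c$ in turn, we find a perfect matching $M_c$ of $G-V(F_c)$. It will consist of thick edges not used by earlier matchings, and it will satisfy
$$\sum_{\tau\text{ thick}}|M_c\cap\tau|/|\tau|\le4p^2/k.\tag{7}$$
By (4) and (7), these matchings together use at most a $4\delta$ fraction of any thick class.

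Let $H$ be the graph of unused thick edges on $V\setminus V(F_c)$. Note that $Z\subseteq V(F_c)$. By (1), (4) and (N1), $H$ is intact. Put $y=y_{E_c\setminus F}$. Apply Lemma 10 with uniform distributions and with $b_{g,i}$ equal to the row sum of $y$ at $P_i$. We use only the signing $\sigma_1$.

Since $F_c$ is a matching, $E_c\setminus F$ has exactly $|P_i\cap V(H)|$ ends in $P_i$. So the row and column sums of $y$ at $P_i$ are $|P_i^+|$ and $|P_i^-|$.

Spread weight $y(a)$ evenly over the edges that fit each direction $a$. By (6) and (S2), every crossing edge gets weight $(1\pm O(\delta))2/k$. By (S1), each vertex $v$ has total weight $1+\eta_v$ with $|\eta_v|=O(\delta)$. The errors $\eta_v$ sum to zero on every cell.

For each unordered pair $\{u,v\}$ in a cell $W$, divide $(\eta_u-\eta_v)/|W|$ evenly among the links from $u$ to $v$ whose edges all cross. By (S4) there are $\Omega(\gamma n^3)$ of them. On each such link, subtract its share from the first and third edges, and add it to the second and fourth. The total weight at $u$ falls by $\sum_{v\in W}(\eta_u-\eta_v)/|W|=\eta_u$, so it becomes exactly $1$.

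An edge lies on $O(|W|n^2)$ links with both ends in $W$. Summing over the $2p$ cells, its weight changes by $O(p\delta/(\gamma n))\le1/k$. We obtain a fractional perfect matching of a bipartite graph, with weights in $[0,4/k]$. By Birkhoff's theorem, some perfect matching $M_c$ of crossing edges satisfies (7).

Let $D_c(a)$ be $y(a)$ minus the number of edges of $M_c$ that fit $a$. This matrix has zero row and column sums. The sum $D=\sum_{c\text{ loose}}D_c$ is supported on directions of thick classes. By (4), (6) and (7), its entries for a class $\tau$ are $O(\delta|\tau|)$ in absolute value.

### 5.4 Distributing the remaining edges

Remove the perfect matchings $F_c\cup M_c$ of all loose colours, and from now on let $H$ be the remaining graph. It is $rN$-regular. Its edges in $F$ are exactly those with batched colours, so it is intact. By Kőnig's theorem, **it suffices to split $H$ into $N$ spanning $r$-regular bipartite graphs.**

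Use the splitting fact to write $D=D^{(1)}+\dots+D^{(N)}$. For each batch $g$, let $y_g=y_{E_c}$ for some colour $c$ of that batch, and put
$$R_g=r\,y_g+D^{(g)}.$$
The **quota** of the slot $(g,a)$ is $R_g(a)$. By the definition of $D$, the quotas of a class $\tau$ sum to $|\tau^H|$. Put $\pi_{(g,a)}=R_g(a)/|\tau^H|$. Then
$$\pi_x=(1\pm O(\delta))\frac{2\rho_\tau}N\ \ \text{(thick)},\qquad 0\le\pi_x\le\frac{2Tr}{\alpha k}\ \ \text{(thin)},\qquad 0\le\pi_x\le\frac{rs}{\alpha k}\ \ \text{(star)}.\tag{8}$$
All these values are at most $\mu$.

Apply Lemma 10 to $H$ with these distributions, and with $b_{g,i}$ equal to the row sum of $y_g$ at $P_i$. Under $\sigma_g$,
$$R_g\text{ has row sum }r|P_i^+|\text{ and column sum }r|P_i^-|\text{ at }P_i,\text{ and row sum }r\text{ at each }z\in Z.\tag{9}$$
We now assign each edge to a slot that it fits, meeting all quotas exactly. Discard slots of quota zero.

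**A fractional assignment.** Fix $\tau$ and write $m=|\tau^H|$. Divide each edge among the slots it fits, in proportion to $\pi$. By (S2) and (S3), slot $x$ receives mass $m\pi_x(1+\eta_x)$, where $|\eta_x|=O(\delta)$ and $\sum_x\pi_x\eta_x=0$.

On the space of vectors $\lambda$ with $\sum_x\pi_x\lambda_x=0$, consider the linear map
$$(\Phi\lambda)_x=\sum_{x'\text{ from another batch}}\pi_{x'}(\lambda_x-\lambda_{x'})=\lambda_x-\pi_{\bar x}(\lambda_x-\lambda_{\bar x}).$$
Here $\bar x$ is the other slot of $\tau$ in the batch of $x$, and the last term is absent if there is none. The map preserves this space. It differs from the identity by at most $2\mu\le1/2$ in the $\ell_\infty$ operator norm. So $\Phi\lambda=\eta$ has a solution with $\|\lambda\|_\infty=O(\delta)$.

For each unordered pair $\{x,x'\}$ from different batches, move mass $m\pi_x\pi_{x'}(\lambda_x-\lambda_{x'})$ from $x$ to $x'$, evenly over the edges that fit both. Now every quota is met. By (S2), the share of an edge in $x$ has changed by $O(\delta\pi_x)$. So each edge has share $(1\pm O(\delta))\pi_x/\rho_\tau$ in every slot $x$ that it fits.

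**Random rounding.** Assign the edges independently according to their shares. Let $A_g$ be the set of edges assigned to slots of batch $g$.

A **switch** is a tuple $(u,v;g,h)$ with $g\ne h$, where $u,v$ are distinct vertices of the same $P_i$ that agree in both $\sigma_g$ and $\sigma_h$. A **route** for it is a link from $u$ to $v$ whose edges cross both signings and lie, in order, in $A_g,A_h,A_g,A_h$.

With positive probability, all of the following hold.

- **(A1)** Every $v\notin Z$ has degree $(1\pm O(\delta))r\le2r$ in every $A_g$.
- **(A2)** For distinct $u,v$ and $g\neq h$, at most $5n/N^2$ paths of two thick edges from $u$ to $v$ have their first edge in $A_g$ and their second in $A_h$.
- **(A3)** Every switch has at least $\gamma n^3/(20N^4)$ routes.
- **(A4)** In a class with $m$ edges in $H$, each slot receives its quota up to an error of $m^{0.6}$. For slots $x,x'$ of that class from different batches, at least $mn^{-0.02}$ edges assigned to $x$ fit $x'$.

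To check this, note that by (8) a thick edge crossing $\sigma_g$ enters $A_g$ with probability $(1\pm O(\delta))2/N$. The other edges at a vertex $v\notin Z$ contribute $O(p\beta Tr/\alpha)+|Z|\le\delta r$ to its expected degree. With (S1), Chernoff's bound gives (A1) and (A2).

By (S4), the expected number of routes for a switch is at least $\gamma n^3/(15N^4)$. An edge at $u$ or $v$ has influence at most $n^2$, and every other edge has influence at most $4n$. The squared influences sum to $O(n^5)$, so McDiarmid's inequality gives (A3).

For (A4), we have $m\ge n^{0.99}$. Also $1/\pi_x=(t\log n)^{O(1)}$. For thick classes this follows from (8). For the other classes, positive quotas are at least $r$ and $m\le Tk$. By (S2), the second count in (A4) has mean at least $m\pi_x/20\geq mn^{-0.01}$, so Chernoff's bound gives both statements.

There are polynomially many events, each failing with probability $\exp(-n^{\Omega(1)})$. Fix an outcome satisfying (A1)–(A4).

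**Meeting the quotas.** In each class, move edges one at a time from overfull slots to underfull slots that they fit. If the two slots belong to the same batch, use two moves, through a slot of another batch. At most $4Nm^{0.6}$ moves are needed.

Never move an edge twice. Also avoid edges at any vertex outside $Z$ that has already taken part in at least $n^{0.9}$ moves in this class. These rules exclude at most
$$4Nm^{0.6}(1+2n^{0.1})<mn^{-0.02}$$
edges, so (A4) always provides a move. Over all classes, a vertex outside $Z$ meets at most $t^{O(1)}n^{0.9}\le\delta r$ moved edges.

We obtain a partition $H=H_1\cup\dots\cup H_N$ that meets all quotas, in which every edge of $H_g$ crosses $\sigma_g$. The notation $A_g$ continues to refer to the assignment before the moves.

### 5.5 Making the degrees exact

Put $\eta(v,g)=d_{H_g}(v)-r$. By (9), this is zero for $v\in Z$. By (A1) and the bound on moved edges, $|\eta(v,g)|\le\Lambda$ for an integer $\Lambda=\Theta(\delta r)$.

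Call an integer array, with rows indexed by $P_i$ and columns by batches, **neutral** if every row sums to zero and every column $g$ sums to zero on each cell of $\sigma_g$. Since $H$ is $rN$-regular, (9) shows that $\eta$ is neutral on each $P_i$. Writing $\mathbf e$ for unit vectors, the **array of a switch** $(u,v;g,h)$ is
$$(\mathbf e_u-\mathbf e_v)\otimes(\mathbf e_g-\mathbf e_h).$$
It is neutral, and its negative is the array of $(v,u;g,h)$.

**Lemma 11.** The array $\eta$ is a sum of switch arrays such that, for each pair of batches, each vertex is an endpoint of $O(\Lambda/N)$ switches using that pair.

*Proof.* Work in one part $P=P_i$. Apply the splitting fact with vertices as rows and cells as columns. It writes $\eta=\eta_1+\dots+\eta_\Lambda$, where each $\eta_j$ is neutral with entries in $\{0,\pm1\}$. Give each $j$ an ordered pair of distinct *pivot* batches, using each pair $O(\Lambda/N^2)$ times.

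Let $\eta_j$ have pivots $(h,h')$. We reduce it to zero by subtracting switch arrays in three rounds. Neutrality is preserved throughout.

*Round 1.* In each cell of $\sigma_h$, pair the entries $+1$ of column $h$ with its entries $-1$. For such a pair $(u,v)$, use (S6) to choose a batch $g\ne h$ in which $u$ and $v$ agree, and subtract the array of $(u,v;h,g)$. Now column $h$ is zero, and all entries have absolute value at most $2$.

*Round 2.* Since the rows sum to zero, the array is a sum of *$g$-tokens* $\pm\mathbf e_v\otimes(\mathbf e_g-\mathbf e_{h'})$ with $g\notin\{h,h'\}$, at most two for each $(v,g)$. For each token, independently choose a uniformly random $v'\in P$ that agrees with $v$ in $\sigma_g$ and $\sigma_{h'}$ and is plus in $\sigma_h$. Move the token to $v'$. This takes one switch, or none if $v'=v$.

Let $X_j(v,g)$ be the number of $g$-tokens that arrive at $v$. By (S5), its mean is at most $2|P|\cdot10/|P|=20$.

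*Round 3.* The array is now supported on vertices that are plus in $\sigma_h$. For each $g\ne h$, pair the positive and negative units of column $g$ within each cell of $\sigma_g$. For each pair $(u,v)$, subtract the array of $(u,v;g,h)$. All columns other than $h$ become zero. Column $h$ is then zero too, because the rows sum to zero.

Now count the switches for $\eta_j$ with endpoint $v$. For a non-pivot batch $g$, each of the pairs $\{g,h\}$ and $\{g,h'\}$ is used at most $2+X_j(v,g)$ times. The pair $\{h,h'\}$ is used at most $1+\sum_gX_j(v,g)$ times. No other pair is used.

A fixed pair of batches contains one pivot for $O(\Lambda/N)$ indices $j$, and both pivots for $O(\Lambda/N^2)$ indices. So its total use at $v$ is at most $O(\Lambda/N)$ plus a sum of independent indicators of mean $O(\Lambda/N)$. Since $\Lambda/N\ge n^{0.99}$, Chernoff's bound and a union bound finish the proof. ∎

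Exchanging batches $g$ and $h$ on the four edges of a route subtracts the array of its switch from $\eta$. Each edge still crosses the signing of its batch. So it remains to choose edge-disjoint routes for the switches of Lemma 11, avoiding the edges moved in Section 5.4.

Process the switches in a fixed order. Call an edge *spent* if it was moved or lies on a route already chosen. For each switch, choose uniformly at random a route with no spent edge. Stop early if some vertex outside $Z$ meets more than $\gamma r/t$ spent edges of some $A_g$.

*Many routes are available until the process stops.* To count routes with a spent first or second edge, choose these two edges using the stopping rule and (A1), and then choose the other two using (A2). The last two positions are symmetric. Since $r\le n/N$, the number of routes with a spent edge is at most
$$4\cdot\frac{\gamma r}t\cdot2r\cdot\frac{5n}{N^2}\le\frac{40\gamma n^3}{tN^4}.$$
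By (A3), at least $\gamma n^3/(40N^4)$ routes remain.

*With positive probability the process does not stop early.* Fix a vertex $x\notin Z$ and a batch $g$. By Lemma 11, there are $O(\Lambda n)$ switches using $g$. The following bounds hold conditionally on any history.

- The vertex $x$ is an endpoint of $O(\Lambda)$ of these switches.
- For each of them, (A2) shows that $x$ is the middle vertex of the chosen route with probability $O(1/(\gamma n))$.
- For each of them, (A1) and (A2) show that $x$ is the second or fourth vertex with probability $O(N/(\gamma n))$.

The last event requires an edge from $x$ to an endpoint of the switch, lying in one of the two batches of that switch. Each of the at most $2r$ edges of $A_g$ at $x$ serves $O(\Lambda)$ switches using $g$. Each other edge at $x$ determines the second batch, and so serves $O(\Lambda/N)$ of them. Thus the last event is possible for only $O(\Lambda n/N)$ switches.

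It follows that the number of chosen routes using $g$ with $x$ in their interior is stochastically dominated by a sum of independent indicators of mean $O(\Lambda/\gamma)$. By Chernoff's bound, with positive probability this number is $O(\Lambda/\gamma)$ for all $x$ and $g$. In that case, the number of spent edges of $A_g$ at $x$ is always at most
$$\delta r+O(\Lambda/\gamma)=O(t^{-16}r)<\gamma r/t.$$
So the process never stops early.

After all the exchanges, $\eta=0$. Every $H_g$ is then $r$-regular, and it is bipartite with bipartition $\sigma_g$. Kőnig's theorem gives $rN$ perfect matchings. Together with the $k-rN$ perfect matchings of the loose colours, they form a proper $k$-edge-colouring of $G$. This proves Theorem 3, and hence Theorem 1. ∎

## 6. Proof of Theorem 2

As before, Lemma 4 lets us assume that $G$ is $k$-regular with $k=\Delta$. It increases $n$ by only a constant factor. Put
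$$t=\lceil\max\{t_0,\ n/k,\ \log\log n\}\rceil.$$
If $n<t^{C_0}$, Lemma 5 with singletons takes time $2^{t^{O(1)}}$.

Otherwise, compute the partition $\mathcal Q$ of Section 3. Let $q=t^{O(1)}$ be its number of classes, and let $\mathbf m$ be the $\mathcal Q$-type of $E$. By Theorem 3, we must decide whether $\mathbf m$ is a sum of $k$ types of $\mathcal Q$-factors. We use the Steinitz lemma in the manner of Eisenbrand and Weismantel [18].

Apply Lemma 8 with $\phi(e)$ equal to the unit vector of the $\mathcal Q$-class of $e$. If a solution exists, there is one whose types are all within distance $K=40p^2+8pq$ of $\mathbf m/k$. By the Steinitz lemma, these types can be ordered so that the $i$th partial sum is within distance $qK$ of $i\mathbf m/k$.

Build a layered digraph whose layer $i$, for $0\le i\le k$, consists of the integer vectors within distance $qK$ of $i\mathbf m/k$. Join vectors in consecutive layers when their difference is the type of a $\mathcal Q$-factor. A solution exists exactly when there is a path from $0$ in layer $0$ to $\mathbf m$ in layer $k$.

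Each layer has at most $(2qK+1)^q=2^{t^{O(1)}}$ vectors, so the total time is $2^{t^{O(1)}}n^{O(1)}$. Since $2^{(\log\log n)^{O(1)}}=O(n)$, this is $2^{O((n/\Delta)^C)}n^{O(1)}$ for an absolute constant $C$. ∎

## References

1. I. Holyer. The NP-completeness of edge-coloring. *SIAM J. Comput.* 10 (1981).
2. A. Björklund, T. Husfeldt, M. Koivisto. Set partitioning via inclusion–exclusion. *SIAM J. Comput.* 39 (2009).
3. S. Akmal, T. Koana. Faster edge coloring by partition sieving. STACS 2025; arXiv:2501.05570.
4. Ł. Kowalik, A. Socała. Tight lower bounds for list edge coloring. SWAT 2018; arXiv:1804.02537.
5. A. S. Kulikov, I. Mihajlin. If edge coloring is hard under SETH, then SETH is false. arXiv:2607.21276.
6. OpenAI. The exponential time hypothesis is false. Preprint, October 2026.
7. Ajaykrishnan E S, D. Lokshtanov, S. Saurabh, J. Xue. After ETH: Directed Hamiltonicity in subexponential time. arXiv:2612.06420.
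8. A. G. Chetwynd, A. J. W. Hilton. Star multigraphs with three vertices of maximum degree. *Math. Proc. Cambridge Philos. Soc.* 100 (1986).
9. G. Chen, F. Folz, S. Shan. Sharp bounds for the Overfull Conjecture in graphs and multigraphs. arXiv:2611.32763.
10. M. Cygan, Ł. Kowalik. Channel assignment via fast zeta transform. *Inform. Process. Lett.* 111 (2011).
11. A. J. W. Hilton. Hamiltonian decompositions of complete graphs. *J. Combin. Theory Ser. B* 36 (1984).
12. L. Perković, B. Reed. Edge coloring regular graphs of high degree. *Discrete Math.* 165/166 (1997).
13. O. V. Borodin, A. V. Kostochka, D. R. Woodall. List edge and list total colourings of multigraphs. *J. Combin. Theory Ser. B* 71 (1997).
14. V. S. Grinberg, S. V. Sevast'yanov. Value of the Steinitz constant. *Funct. Anal. Appl.* 14 (1980).
15. H. J. Ryser. A combinatorial theorem with an application to Latin rectangles. *Proc. Amer. Math. Soc.* 2 (1951).
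16. I. Bárány, V. S. Grinberg. On some combinatorial questions in finite-dimensional spaces. *Linear Algebra Appl.* 41 (1981).
17. F. Eisenbrand, G. Shmonin. Carathéodory bounds for integer cones. *Oper. Res. Lett.* 34 (2006).
18. F. Eisenbrand, R. Weismantel. Proximity results and faster algorithms for integer programming using the Steinitz lemma. *ACM Trans. Algorithms* 16 (2020).
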